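\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Differential inclusions and Hamiltonian stationary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider critical points of the area among gradient graphs, that is, weak solutions of the variational Hamiltonian stationary equation. In every dimension $n\ge3$ we construct $C^{1,1}$ solutions that are not $C^2$ on any open set. Thus a bound on the Hessian gives no partial regularity. In particular, the smallness assumption in the regularity theorem of Chen \& Warren cannot be removed, and the variational and geometric forms of the equation are not equivalent for $C^{1,1}$ potentials. The solutions come from a laminate of infinite rank, generated by a state that splits into three pure states and a rotated negative copy of itself.
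\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\noindent
We construct irregular solutions of the Euler--Lagrange equation of the area in the class of Lagrangian graphs. For a real symmetric $n\times n$ matrix $X$ set
\begin{equation}\label{F}
F(X):=\sqrt{\det(I+X^2)},\qquad\text{so that}\qquad DF(X)=F(X)\,X(I+X^2)^{-1}.
\end{equation}
If $\Omega\subset\R^n$ is open, $\int_\Omega F(D^2u)\,dx$ is the area of the graph $\{(x,\nabla u(x))\}\subset\R^{2n}$. We write $X:Y=\Tr(XY)$. A function $u\in C^{1,1}_{\rm loc}(\Omega)$ is a \emph{weak solution} of the variational Hamiltonian stationary equation if
\begin{equation}\label{HS}
\int_\Omega DF(D^2u):D^2\eta\,dx=0\qquad\forall\,\eta\in C^\infty_c(\Omega).
\end{equation}
Its \emph{phase} is $\theta:=\sum_i\arctan x_i$, where the $x_i$ are the eigenvalues of $D^2u$.

Regularity and partial regularity of weak solutions are known under additional hypotheses, such as a small Hessian or a phase of class $W^{1,2}$ (see Section \ref{sec:motivation}). These results leave open whether a solution whose Hessian is merely bounded must be smooth almost everywhere, or indeed anywhere. We show that the answer is negative for all $n\ge3$. There are weak solutions with bounded Hessian whose phase is close to $\pi/2$ on a set of positive measure in every ball, and close to $-\pi/2$ on another such set (Theorem \ref{main} and Corollary \ref{entire}). For $n=3$ they approximate in $C^1$, with the same boundary data, every smooth function whose Hessian is close to a large multiple of a given invertible indefinite matrix.

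Our starting point is an idea that Albin, Nesi \& Palombaro \cite{ANP} developed for polycrystals, following Nesi \& Milton \cite{NM}. Given a differential inclusion with a large symmetry group, one looks for a ``seed'': a state obtained by laminating a pure state with a rotated and dilated copy of the seed itself. Iterating this single relation produces a laminate of infinite rank. We allow three pure states in each round, and our dilation factor is $-1$. After two rounds the construction closes up into a $T_6$ configuration, of the kind that goes back to Scheffer \cite{Sche} and Tartar \cite{Ta}. M\"uller \& \v Sver\'ak \cite{MS} and Sz\'ekelyhidi \cite{Sz} used such configurations to obtain nowhere $C^1$ solutions of elliptic systems. In those papers the integrand is built to fit the configuration, whereas here it is prescribed.

The scheme has three steps. First, we rewrite \eqref{HS} as a differential inclusion and blow it down: for large Hessians, $F$ behaves like $|\det|$. Lamination for the limit inclusion obeys a very simple rule (Section \ref{sec:rankone}), which allows us to write down a seed explicitly (Proposition \ref{seed}). Second, we show that the seed is nondegenerate. It therefore survives when we return from $|\det|$ to the area, together with a whole neighbourhood of states (Proposition \ref{stable}). Third, we pass from laminates to exact solutions by the Baire category method, in the form used in \cite{Ki} and \cite{DS}. The tools for this last step are standard, and we prove them in Appendix \ref{app}.

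Two questions are not addressed here. One is the case $n=2$. The other is the smallest bound on the Hessian that is compatible with irregular solutions.

\section{Geometric motivation: Hamiltonian stationary graphs}\label{sec:motivation}
\noindent
A Lagrangian submanifold of $\mathbb C^n$ is called Hamiltonian stationary if its area is critical under Hamiltonian deformations. The notion is due to Oh \cite{Oh}, and it is central in the approach of Schoen \& Wolfson \cite{SW} to area minimization among Lagrangian surfaces. For a gradient graph, the Hamiltonian $\eta(x)$ generates the variation $u+t\eta$, and this leads to \eqref{HS}. When $u$ is smooth, \eqref{HS} is equivalent to the \emph{geometric} equation
\begin{equation}\label{geo}
\Delta_g\theta=0,\qquad g=I+(D^2u)^2 .
\end{equation}
The solutions with constant phase are the special Lagrangian graphs of Harvey \& Lawson \cite{HL}.

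Equation \eqref{HS} is a fourth order equation in double divergence form. It is elliptic, but $F$ is not convex. Chen \& Warren \cite{CW} studied the weak forms of both \eqref{HS} and \eqref{geo}, the latter for $\theta\in W^{1,2}_{\rm loc}$. They proved that there is $c(n)>0$ such that every weak solution of \eqref{HS} with $\|u\|_{C^{1,1}}\le c(n)$ is smooth. The theory was extended to symplectic manifolds by Bhattacharya, Chen \& Warren \cite{BCW}. Bhattacharya \& Skorobogatova \cite{BS1} proved partial regularity for critical points of uniformly convex functionals of the Hessian. This applies to the area in the range of Hessians where it is uniformly convex.

For Hessians of arbitrary size, the strongest result we know is due to Bhattacharya, Orriols \& Skorobogatova \cite{BOS}. Lipschitz Hamiltonian stationary graphs with $\theta\in W^{1,2}_{\rm loc}$ are smooth outside a set of codimension five, and the codimension is sharp. The sharpness provides singular examples in dimension five and higher, which are smooth almost everywhere. None of these results is used in our proofs.

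From now on $n=3$, except in Corollary \ref{entire}, and $\Sym$ denotes the symmetric $3\times3$ matrices. For $\eps>0$ and $\la=\eps^{-1/2}$ define
\begin{equation}\label{Beps}
B_\eps(X):=\la^{-2}DF(\la X)=\sqrt{\det(\eps I+X^2)}\;X(\eps I+X^2)^{-1}.
\end{equation}
The last expression is a smooth function of $(\eps,X)$ near every point $(0,X)$ with $\det X\neq0$, and
\begin{equation}\label{B0}
B_0(X)=|\det X|\,X^{-1}=\sign(\det X)\cof X .
\end{equation}
We call the elements of $\Sym\times\Sym$ \emph{states}, and we denote by
\[
K_\eps:=\{(X,B_\eps(X))\}\subset\Sym\times\Sym
\]
the set of \emph{pure states}. For $\eps=0$ we require $\det X\ne0$. The next lemma follows at once from \eqref{Beps}.

\begin{lemma}\label{link}
Let $\eps=\la^{-2}>0$, $v\in C^{1,1}_{\rm loc}(\Omega)$ and $A\in L^\infty(\Omega;\Sym)$. If
\begin{equation}\label{incl}
\Div\Div A=0\ \text{ in the sense of distributions},\qquad (D^2v,A)\in K_\eps\ \text{ a.e.},
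\end{equation}
then $u=\la v$ is a weak solution of \eqref{HS}.
\end{lemma}

\section{Rank-one connections: the sets $K_\eps$ and $K_0$}\label{sec:rankone}
\noindent
We first describe the jumps that are compatible with the differential constraints in \eqref{incl}. The Hessian jumps by a matrix of rank one, and only the normal-normal component of $A$ has to be continuous.

\begin{definition}\label{chain}
For $\xi\in\R^3\setminus\{0\}$ set
\[
\Lambda_\xi:=\{(t\,\xi\otimes\xi,\,S):\ t\in\R,\ S\in\Sym,\ S\xi\cdot\xi=0\},\qquad\Lambda:=\bigcup_{\xi\ne0}\Lambda_\xi .
\]
Let $K$ be a set of states. A \emph{chain in $K$} of length $k\ge0$, from $W_0$ to $W_k$, is a sequence of states
\begin{equation}\label{step}
W_i=q_iW_{i-1}+(1-q_i)L_i,\qquad i=1,\dots,k,
\end{equation}
with $q_i\in(0,1)$, $L_i\in K$ and $L_i-W_{i-1}\in\Lambda$. We call the $L_i$ its \emph{leaves} and $q_1\cdots q_k$ its \emph{residual mass}.
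\end{definition}

A chain describes a sequential laminate with barycenter $W_k$, in which the core $W_0$ has volume fraction $q_1\cdots q_k$. For $\eps>0$, ellipticity implies that the leaves depend continuously on the state.

\begin{lemma}\label{transv}
Let $\eps>0$, $L\in K_\eps$ and $Z\in L+\Lambda_\xi$. For every $Z'$ near $Z$ there is $L'\in K_\eps$ such that $Z'\in L'+\Lambda_\xi$, and $L'\to L$ as $Z'\to Z$.
\end{lemma}

\begin{proof}
We may assume $|\xi|=1$. Since $F(X)=|\det(I+iX)|$, we have
\[
F(X+t\,\xi\otimes\xi)=F(X)\,|1+it\zeta|,\qquad\zeta:=(I+iX)^{-1}\xi\cdot\xi .
\]
The second derivative of this function at $t=0$ is $F(X)({\rm Re}\,\zeta)^2$. It is positive, because ${\rm Re}\,\zeta=(I+X^2)^{-1}\xi\cdot\xi>0$. Hence $t\mapsto B_\eps(X+t\,\xi\otimes\xi)\xi\cdot\xi$ has positive derivative for every $X$. Given $Z'=(X',A')$, it remains to solve
\[
B_\eps(X'+t\,\xi\otimes\xi)\xi\cdot\xi=A'\xi\cdot\xi
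\]
for $t$ by the implicit function theorem.
\end{proof}

For $\eps=0$ it is convenient to associate with a state $W=(X,A)$ the matrices
\begin{equation}\label{PQ}
P(W):=\tfrac12(\cof X+A),\qquad Q(W):=\tfrac12(\cof X-A).
\end{equation}
A state is determined by $X$ and either one of $P$, $Q$. On $K_0$, $P$ vanishes where $\det X<0$ and $Q$ vanishes where $\det X>0$.

\begin{lemma}\label{rule}
Let $W=(X,A)$, let $Y=X+t\,\xi\otimes\xi$ be invertible, and set $L=(Y,B_0(Y))$ and $W'=qW+(1-q)L$.
\begin{itemize}
\item[(i)] If $\det Y<0$, then $(B_0(Y)-A)\xi\cdot\xi=-2P(W)\xi\cdot\xi$ and $P(W')=qP(W)$.
\item[(ii)] If $\det Y>0$, then $(B_0(Y)-A)\xi\cdot\xi=2Q(W)\xi\cdot\xi$ and $Q(W')=qQ(W)$.
\end{itemize}
\end{lemma}

\begin{proof}
Along the line $t\mapsto X+t\,\xi\otimes\xi$ the cofactor matrix is affine and its action on $\xi$ is constant. So $(\cof Y)\xi\cdot\xi=(\cof X)\xi\cdot\xi$, and $P$ and $Q$ are affine on the segment $[W,L]$. Both claims now follow from \eqref{B0} and \eqref{PQ}.
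\end{proof}

Thus leaves with negative determinant can be added exactly in the null directions of $P$, and adding them does not change those directions. We will use the orthonormal frame
\begin{equation}\label{frame}
\begin{gathered}
f_1=\Big(\frac1{\sqrt6},\frac1{\sqrt2},\frac1{\sqrt3}\Big),\qquad
f_2=\Big(-\frac2{\sqrt6},0,\frac1{\sqrt3}\Big),\\
f_3=\Big(\frac1{\sqrt6},-\frac1{\sqrt2},\frac1{\sqrt3}\Big),
\end{gathered}
\end{equation}
and the matrix
\begin{equation}\label{Pstar}
P_*:=p\diag(-1,-1,2),\qquad p:=1+\frac1{\sqrt3}.
\end{equation}
Since $P_*=p(3e_3\otimes e_3-I)$, we have
\begin{equation}\label{null}
P_*f_i\cdot f_i=0,\qquad P_*f_i\cdot f_j=p\quad(i\ne j).
\end{equation}
The next lemma shows that such a frame of null directions persists under perturbations. Its proof is postponed to Section \ref{sec:proofs}.

\begin{lemma}\label{decomp}
There are smooth maps $(P,D)\mapsto m_i\in\R^3$, $i=1,2,3$, defined near $(P_*,2I)$ and equal to $f_i$ at that point, with the following property. If $P:D=0$, then
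\[
D=2\sum_{i=1}^3m_i\otimes m_i,\qquad Pm_i\cdot m_i=0\quad(i=1,2,3).
\]
\end{lemma}

\section{The seed $Z_*$}\label{sec:seed}
\noindent
Set
\[
R:=\begin{pmatrix}0&0&1\\0&-1&0\\1&0&0\end{pmatrix}\in SO(3),\qquad\gamma(X,A):=(-RXR,\,-RAR).
\]
The map $\gamma$ is a linear involution that preserves $\Lambda$ and $K_0$, and reverses the sign of $\det X$. Conjugation by $R$ exchanges the first and last entries of a diagonal matrix. Define $\mu:=2-\sqrt3$ and
\begin{equation}\label{Xstar}
\begin{aligned}
X_*&:=\diag(-1-\sqrt3,\,-1,\,-1+\sqrt3),\\
X^\sharp&:=X_*+2I=\diag(1-\sqrt3,\,1,\,1+\sqrt3)=-RX_*R .
\end{aligned}
\end{equation}
Then $\cof X^\sharp=\diag(1+\sqrt3,-2,1-\sqrt3)$, and a direct computation gives
\begin{equation}\label{key}
\cof X^\sharp=\mu P_*+RP_*R,\qquad\cof X_*=P_*+\mu RP_*R .
\end{equation}
The second identity is the first one conjugated by $R$. Our seed is the state
\[
Z_*:=(X_*,A_*),\qquad A_*:=P_*-\mu RP_*R .
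\]
By \eqref{key}, it satisfies $P(Z_*)=P_*$ and $Q(Z_*)=Q_*:=\mu RP_*R$.

\begin{proposition}\label{seed}
There is a chain in $K_0$ of length three from $Z_*$ to $\gamma Z_*$. The first components of its leaves are indefinite and have negative determinant.
\end{proposition}

\begin{proof}
Take $q_1=5/6$, $q_2=3/5$ and $q_3=2\mu$. These numbers lie in $(0,1)$, and their product is $\mu$. Set
\[
X_i:=X_*+2\sum_{j\le i}f_j\otimes f_j,\qquad Y_i:=X_{i-1}+\frac{2}{1-q_i}\,f_i\otimes f_i .
\]
Then $X_i=q_iX_{i-1}+(1-q_i)Y_i$ and $X_3=X^\sharp$. We have $\det X_*=2$ and $\det X^\sharp=-2$, and hence
\begin{align*}
\det X_1&=2+2(\cof X_*)f_1\cdot f_1=2+\frac{\sqrt3-3}{3}=p,\\
\det X_2&=-2-2(\cof X^\sharp)f_3\cdot f_3=-2+\frac{3+\sqrt3}{3}=p-2 .
\end{align*}
The determinant is affine on lines of rank one, so
\[
(1-q_i)\det Y_i=\det X_i-q_i\det X_{i-1}.
\]
For $i=1,2,3$ the right-hand side equals
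\[
p-\frac53,\qquad\frac25\,p-2,\qquad-2+2\mu(2-p),
\]
and all three numbers are negative. Since $Y_i\ge X_*$, each $Y_i$ also has a positive eigenvalue, and so it is indefinite.

Let $L_i=(Y_i,B_0(Y_i))$ and define $W_i$ by \eqref{step}, with $W_0=Z_*$. By Lemma \ref{rule}(i), $P(W_i)=q_1\cdots q_iP_*$. By the same lemma and \eqref{null}, $L_i-W_{i-1}\in\Lambda_{f_i}$. Finally, $W_3$ has first component $X^\sharp=-RX_*R$ and, by \eqref{key}, second component
\[
2\mu P_*-\cof X^\sharp=\mu P_*-RP_*R=-RA_*R .\qedhere
\]
\end{proof}

Following this chain by its image under $\gamma$, we obtain a closed chain of length six from $Z_*$ to itself. The next proposition transfers it from $K_0$ to $K_\eps$, and allows its end point to vary in an open set. It plays the role of the nondegeneracy condition in \cite{MS}.

\begin{proposition}\label{stable}
Let $X_0\in\Sym$ be invertible and indefinite. There exist $\eps_0>0$, a state $Z_0=(X_0,A_0)$, an open ball $U_0$ centered at $Z_0$, and a bounded open set $\mathcal O\subset\Sym$ whose closure consists of invertible indefinite matrices, such that the following holds. For $0<\eps<\eps_0$ and every $Z\in U_0$ there is a chain of length six from $Z_0$ to $Z$ in
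\[
K'_\eps:=\{(Y,B_\eps(Y)):\ Y\in\mathcal O\}.
\]
Three of its leaves have $\det Y<0$ and three have $\det Y>0$.
\end{proposition}

The proof of Proposition \ref{stable} is postponed to Section \ref{sec:proofs}.

\subsection{Solution to the underlying differential inclusion}
Fix $X_0$ and $\eps\in(0,\eps_0)$ as in Proposition \ref{stable}. Let $U$ be the set of end points of all chains in $K'_\eps$ that start in $U_0$. In particular $U_0\subset U$.

\begin{theorem}\label{laminates}
The set $U$ is open and bounded. For every $Z\in U$ and $\delta>0$ there is a chain in $K'_\eps$ from $Z_0$ to $Z$ such that
\begin{itemize}
\item[(i)] its residual mass is less than $\delta$;
\item[(ii)] both signs of $\det Y$ occur among its leaves;
\item[(iii)] the half-open segments $[W_{i-1},L_i)$ are contained in $U$.
\end{itemize}
\end{theorem}

\begin{proof}
The set $U$ lies in the convex hull of $U_0\cup K'_\eps$, and so it is bounded. We prove that it is open by induction on the length of the chain. Let $Z=qW+(1-q)L$, where $W$ is an interior point of $U$, $L\in K'_\eps$ and $L-W\in\Lambda_\xi$. For $Z'$ near $Z$, let $L'$ be given by Lemma \ref{transv}; it belongs to $K'_\eps$ because $\mathcal O$ is open. The state
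\[
W':=q^{-1}\big(Z'-(1-q)L'\big)
\]
is close to $W$, so $W'\in U$. Moreover $L'-W'=q^{-1}(L'-Z')\in\Lambda_\xi$. Hence $Z'\in U$.

Given $Z\in U$, take a chain that ends at $Z$ and starts in $U_0$. By Proposition \ref{stable} we can extend it backwards so that it starts at $Z_0$. The same proposition gives a closed chain from $Z_0$ to $Z_0$, with residual mass less than one. Placing sufficiently many copies of it at the beginning, we obtain (i) and (ii). Property (iii) follows from the definition of $U$.
\end{proof}

For an open set $\Omega\subset\R^3$ we denote by $\mathcal T(\Omega)$ the linear space of fields $(D^2\varphi,S)$ with $\varphi\in C_c^\infty(\Omega)$, $S\in C_c^\infty(\Omega;\Sym)$ and $\Div\Div S=0$. These fields have mean zero; for $S$, test the equation with quadratic polynomials. Set $C=(0,1)^3$.

\begin{corollary}\label{osc}
For every $Z\in U$ and $\delta>0$ there is $\omega\in\mathcal T(C)$ such that $Z+\omega$ takes values in $U$,
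\[
\int_C\dist(Z+\omega,K'_\eps)\,dx<\delta,
\]
and the determinant of the first component of $Z+\omega$ takes both signs in $C$.
\end{corollary}

\begin{proof}
Take a chain from $Z_0$ to $Z=W_k$ as in Theorem \ref{laminates}, with small residual mass. Choose $L_i'\in(W_i,L_i)$ close to $L_i$, so that the determinant of the first component keeps its sign. Then $W_i$ is a proper convex combination of $W_{i-1}$ and $L_i'$, the segment $[W_{i-1},L_i']$ lies in $U$, and the new weight of $W_{i-1}$ is less than $q_i$.

Apply Lemma \ref{wave} in $C$ to the splitting of $W_k$ into $W_{k-1}$ and $L'_k$. Apply it again, to the splitting of $W_{k-1}$, in each cube on which the resulting field equals $W_{k-1}$, and continue in this way. After $k$ steps we obtain a field $Z+\omega$ with values in $U$ that takes each of the values $L_i'$. It equals one of them outside a set whose measure exceeds the residual mass by an arbitrarily small amount. Since $U$ is bounded, the claim follows.
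\end{proof}

\section{Nowhere $C^2$ solutions}\label{sec:main}

\begin{theorem}\label{main}
Let $X_0\in\Sym$ be invertible and indefinite. There exist $\delta_0,\la_0,M>0$ with the following property. Let $\la\ge\la_0$, let $\Omega\subset\R^3$ be bounded and open, and let $u_0\in C^\infty(\R^3)$ satisfy
\[
|D^2u_0-\la X_0|\le\delta_0\la\qquad\text{on }\overline\Omega .
\]
Then for every $\rho>0$ there is $u\in C^{1,1}_{\rm loc}(\R^3)$ such that
\begin{itemize}
\item[(i)] $u$ is a weak solution of \eqref{HS} in $\Omega$;
\item[(ii)] $u=u_0$ outside $\Omega$, and $\|u-u_0\|_{C^1}<\rho$;
\item[(iii)] $|D^2u|\le M\la$ and $\big||\theta|-\pi/2\big|\le M/\la\le1$ a.e.\ in $\Omega$;
\item[(iv)] both $\{\theta>0\}$ and $\{\theta<0\}$ have positive measure in every ball contained in $\Omega$.
\end{itemize}
In particular, $u$ is not of class $C^2$, and $\theta$ is not of class $W^{1,1}$, in any ball contained in $\Omega$.
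\end{theorem}

\begin{proof}
We use the notation of Proposition \ref{stable}. Choose $\delta_0$ so that $(X,A_0)\in U_0$ whenever $|X-X_0|\le\delta_0$. Take $\la_0>\eps_0^{-1/2}$ and $\eps=\la^{-2}$. Set $v_0=u_0/\la$ and $w_0=(D^2v_0,A_0)$. Define
\[
\mathcal X_0:=\{w\in w_0+\mathcal T(\Omega):\ w(x)\in U\ \ \forall x\in\overline\Omega\},
\]
and note that $w_0\in\mathcal X_0$. Let $\mathcal X$ be the closure of $\mathcal X_0$ in the weak topology of $L^2(\Omega)$. Since $U$ is bounded, $\mathcal X$ is compact and metrizable.

Every $w\in\mathcal X$ has the form $w_0+(D^2\varphi,S)$, where $\varphi\in W^{2,\infty}(\R^3)$ and $S\in L^\infty(\R^3;\Sym)$ vanish outside $\Omega$, and
\begin{equation}\label{global}
\Div\Div S=0\qquad\text{in }\R^3 .
\end{equation}
By the Arzel\`a--Ascoli theorem, the map $w\mapsto\varphi$ is continuous from $\mathcal X$ to $C^1$.

The inclusion of $\mathcal X$ into $L^2(\Omega)$, with the strong topology, is the pointwise limit of continuous maps, given by mollification. Its points of continuity therefore form a residual subset of $\mathcal X$. Let $w$ be one of them. By Lemma \ref{dense} and a diagonal argument, there are $w_j\in\mathcal X_0$ such that $w_j\rightharpoonup w$ and $\int_\Omega\dist(w_j,K'_\eps)\,dx\to0$. By continuity at $w$ the convergence is strong, and hence
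\begin{equation}\label{inK}
w\in\overline{K'_\eps}\subset K_\eps\qquad\text{a.e.\ in }\Omega .
\end{equation}

For a ball $B\subset\Omega$, consider the two sets
\[
\mathcal G_B^\pm:=\Big\{(X,A)\in\mathcal X:\ \int_B(\det X)^\pm\,dx>0\Big\}.
\]
The determinant is weakly continuous along bounded sequences of gradients, and the functions $t\mapsto t^\pm$ are convex. So these integrals are lower semicontinuous on $\mathcal X$, and the sets $\mathcal G_B^\pm$ are open. They are dense by Lemma \ref{dense}.

By Baire's theorem there is $w=w_0+(D^2\varphi,S)$ that satisfies \eqref{inK}, belongs to $\mathcal G_B^+\cap\mathcal G_B^-$ for all balls $B\subset\Omega$ with rational center and radius, and has $\|\varphi\|_{C^1}<\rho/\la$. Set $u=u_0+\la\varphi$. Then (ii) holds, and (i) follows from Lemma \ref{link}.

By \eqref{inK}, $D^2u/\la\in\overline{\mathcal O}$ a.e.\ in $\Omega$. The matrices in $\overline{\mathcal O}$ are bounded and indefinite, and their eigenvalues are bounded away from zero. Therefore $\theta=\pi/2+O(1/\la)$ where $\det D^2u<0$, and $\theta=-\pi/2+O(1/\la)$ where $\det D^2u>0$. Choosing $M$, and then $\la_0\ge M$, we obtain (iii) and (iv).

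Finally, (iii) and (iv) show that in each ball $\theta$ omits a neighbourhood of $0$ and takes both signs on sets of positive measure. This is impossible for a continuous function, and also for a function in $W^{1,1}$.
\end{proof}

\begin{corollary}\label{entire}
For every $n\ge3$ there is a weak solution of \eqref{HS} in $\R^n$, with $D^2u\in L^\infty(\R^n)$, that is not of class $C^2$ in any ball, and whose phase is not of class $W^{1,1}$ in any ball.
\end{corollary}

\begin{proof}
For $n=3$, apply Theorem \ref{main} with $\Omega=C$ and $u_0=\frac\la2X_0x\cdot x$. Replace the functions $\varphi$ and $S$ in its proof by the sums of their translates under $\mathbb Z^3$. By \eqref{global}, the inclusion \eqref{incl} then holds in all of $\R^3$.

For $n>3$, regard this solution as a function on $\R^n$ that depends only on $x_1,x_2,x_3$. The phase is unchanged. By \eqref{F} we have $DF(\diag(X,0))=\diag(DF(X),0)$, so \eqref{HS} follows from Fubini's theorem.
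\end{proof}

\subsection{Comparison with previously known results}
Corollary \ref{entire} shows that, for $n\ge3$, the smallness assumption in the theorem of \cite{CW} cannot be replaced by boundedness of the Hessian. It also shows that the partial regularity results of \cite{BS1} and \cite{BOS} do not extend to all $C^{1,1}$ weak solutions of \eqref{HS}. Such a solution need not have a phase in $W^{1,2}_{\rm loc}$, so the weak form of \eqref{HS} does not imply the weak form of \eqref{geo}. When the phase is in $W^{1,2}_{\rm loc}$, singularities first appear in dimension five and have codimension five. Our solutions exist in dimension three and are singular everywhere.

\begin{remark}
Letting $\rho\to0$ in Theorem \ref{main} gives infinitely many solutions with the same values of $u$ and $\nabla u$ on $\partial\Omega$. They have uniformly bounded Hessians and converge to $u_0$ in $C^1$, although $u_0$ need not be a solution. For instance, $u_0=\la(\frac12X_0x\cdot x+tx_1^4)$ is admissible for small $t\ne0$. It violates the equation at the origin, by the strict convexity shown in the proof of Lemma \ref{transv}.
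\end{remark}

\begin{remark}
We use only the variations $u+t\eta$. We do not claim that our graphs are stationary as varifolds under all Hamiltonian flows of $\mathbb C^n$. The relation between these two notions resembles the one between outer and inner variations for the minimal surface system, raised by Lawson \& Osserman \cite{LO}. For that system, Hirsch, Mooney \& Tione \cite{HMT} proved that Lipschitz critical points for outer variations are smooth when the domain is two-dimensional.
\end{remark}

\section{Proofs of Lemma \ref{decomp} and Proposition \ref{stable}}\label{sec:proofs}

\subsection{Proof of Lemma \ref{decomp}}
Set $T=(D/2)^{1/2}$. We look for $m_i=TOf_i$, with $O\in SO(3)$ close to the identity. For every such $O$ we have $2\sum_im_i\otimes m_i=2T^2=D$. Consider the two equations
\[
Pm_1\cdot m_1=0,\qquad Pm_2\cdot m_2=0 .
\]
By \eqref{null} they hold at $(P,D,O)=(P_*,2I,I)$. At that point, an infinitesimal rotation of $f_1$ towards $f_3$ changes the first expression at the rate $2p\neq0$ and leaves the second unchanged. A rotation of $f_2$ towards $f_3$ does the same with the roles exchanged. The implicit function theorem gives a solution $O$ that depends smoothly on $(P,D)$. Since $2\sum_iPm_i\cdot m_i=P:D$, the third equation holds whenever $P:D=0$. \qed

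\subsection{Proof of Proposition \ref{stable}}
We first treat the case $Z_0=Z_*$.

\smallskip\noindent
\emph{Step 1: the equations.}
The unknowns are $c=(m_1,\dots,m_6,q_1,\dots,q_6)$, with $m_i\in\R^3$ and $q_i\in(0,1)$. Put $s_i=1$ for $i\le3$ and $s_i=-1$ for $i\ge4$. Starting from $W_0=Z_*$, define $W_i=(X_i,A_i)$ by \eqref{step}, with
\[
Y_i=X_{i-1}+\frac{2s_i}{1-q_i}\,m_i\otimes m_i,\qquad L_i=(Y_i,B_\eps(Y_i)).
\]
Then $X_i=X_{i-1}+2s_im_i\otimes m_i$. The sequence is a chain if and only if the six numbers
\[
E_i:=\big(B_\eps(Y_i)-A_{i-1}\big)m_i\cdot m_i
\]
vanish. The closed chain constructed after Proposition \ref{seed} corresponds to $\eps=0$ and to a value $c_*$ of the unknowns. For $i\le3$ this value has $m_i=f_i$, $m_{i+3}=Rf_i$ and $q_{i+3}=q_i$. The six matrices $Y_i$ at $c_*$ are invertible and indefinite, with $s_i\det Y_i<0$. Hence the map
\[
\Phi_\eps(c):=(W_6,E_1,\dots,E_6)\in(\Sym\times\Sym)\times\R^6
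\]
is smooth in $(\eps,c)$ near $(0,c_*)$, and $\Phi_0(c_*)=(Z_*,0)$.

We claim that $D\Phi_0(c_*)$ is surjective. Granting this, the implicit function theorem solves $\Phi_\eps(c)=(Z,0)$, with $c$ close to $c_*$, for all $(\eps,Z)$ close to $(0,Z_*)$. The proposition then follows, with $\mathcal O$ a union of small balls around the six matrices $Y_i$.

\smallskip\noindent
\emph{Step 2: the constraints are independent.}
From now on $\eps=0$. The number $E_i$ depends only on the unknowns with index at most $i$. By Lemma \ref{rule},
\[
E_i=-2P(W_{i-1})m_i\cdot m_i\quad(i\le3),\qquad E_i=2Q(W_{i-1})m_i\cdot m_i\quad(i\ge4).
\]
At $c_*$ the matrices in these formulas are positive multiples of $P_*$ and $RP_*R$ respectively, and so they are invertible. Thus $\partial E_i/\partial m_i\ne0$, and the differential of $(E_1,\dots,E_6)$ is onto $\R^6$.

To prove the claim, it now suffices to find a smooth map $Z\mapsto c(Z)$, defined near $Z_*$, such that $c(Z_*)=c_*$ and $\Phi_0(c(Z))=(Z,0)$.

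\smallskip\noindent
\emph{Step 3: the midpoint of the chain.}
Let $Z=(X,A)$ be close to $Z_*$, and write $Q=Q(Z)$. We look for $H\in\Sym$ and $a,b\in\R$ such that
\begin{equation}\label{mid}
\cof H=aP_*+b^{-1}Q,\qquad P_*:(H-X_*)=0,\qquad Q:(H-X)=0 .
\end{equation}
These are eight equations in eight unknowns. For $Z=Z_*$ they are solved by $(H,a,b)=(X^\sharp,\mu,\mu)$, because of \eqref{key} and because $P_*$ and $Q_*$ are traceless. Let $(\dot H,\dot a,\dot b)$ be in the kernel of the linearization at this point, that is,
\begin{equation}\label{lin}
D\cof(X^\sharp)[\dot H]=\dot aP_*-\mu^{-2}\dot b\,Q_*,\qquad P_*:\dot H=Q_*:\dot H=0 .
\end{equation}
The map $D\cof(X^\sharp)$ preserves diagonal matrices. It multiplies the off-diagonal entry $(i,j)$ by $-X^\sharp_{kk}\neq0$, where $\{i,j,k\}=\{1,2,3\}$. The right-hand side of the first equation in \eqref{lin} is diagonal, so $\dot H$ is diagonal.

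The matrices $P_*$ and $Q_*$ form a basis of the traceless diagonal matrices. The last two equations in \eqref{lin} therefore give $\dot H=tI$ for some $t\in\R$. Now
\[
D\cof(X^\sharp)[I]=(\Tr X^\sharp)I-X^\sharp
\]
has trace $6$. Taking the trace of the first equation in \eqref{lin} yields $t=0$, and then $\dot a=\dot b=0$. By the implicit function theorem, \eqref{mid} has a solution $(H,a,b)$ that depends smoothly on $Z$.

\smallskip\noindent
\emph{Step 4: the directions.}
Apply Lemma \ref{decomp} to the pair $(P_*,H-X_*)$. This gives $m_1,m_2,m_3$ with
\[
H-X_*=2\sum_{i=1}^3m_i\otimes m_i,\qquad P_*m_i\cdot m_i=0 .
\]
Apply it also to the pair $(b^{-1}RQR,\,R(H-X)R)$, which is close to $(P_*,2I)$, and multiply the resulting vectors by $R$. This gives $m_4,m_5,m_6$ with
\[
H-X=2\sum_{i=4}^6m_i\otimes m_i,\qquad Qm_i\cdot m_i=0 .
\]
Keep $q_1,q_2,q_4,q_5$ as in $c_*$, and choose $q_3$ and $q_6$ so that $q_1q_2q_3=a$ and $q_4q_5q_6=b$. This defines $c(Z)$.

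By Lemma \ref{rule}(i) we have $E_1=E_2=E_3=0$, $X_3=H$ and $P(W_3)=aP_*$. By \eqref{mid},
\[
Q(W_3)=\cof H-aP_*=b^{-1}Q .
\]
By Lemma \ref{rule}(ii) we then have $E_4=E_5=E_6=0$, $X_6=X$ and $Q(W_6)=Q$. Hence $W_6=Z$, which proves the claim.

\smallskip\noindent
\emph{Step 5: general $X_0$.}
By Sylvester's law of inertia, $X_0=\sigma\,G^tX_*G$ for some invertible $G$ and some $\sigma\in\{1,-1\}$. By \eqref{B0}, the linear isomorphism
\[
\Gamma(X,A):=\big(\sigma\,G^tXG,\ \sigma(\det G)^2\,G^{-1}AG^{-t}\big)
\]
preserves $K_0$, and it maps $\Lambda_\xi$ onto $\Lambda_{G^t\xi}$. The set $\Gamma^{-1}K_\eps$ is the graph of a map $\widetilde B_\eps$ that is smooth in $(\eps,X)$ near the points $(0,X)$ with $\det X\ne0$, and $\widetilde B_0=B_0$. These are the only properties of $B_\eps$ used in Steps 1--4. We may therefore apply those steps to $\widetilde B_\eps$ and transform the resulting chains by $\Gamma$. This proves the proposition with $Z_0=\Gamma Z_*$. \qed

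\appendix
\section{Convex integration tools}\label{app}
\noindent
The first lemma realizes a single splitting by a localized plane wave.

\begin{lemma}\label{wave}
Let $U\subset\Sym\times\Sym$ be open, let $[W,W']\subset U$ with $W'-W\in\Lambda$, and let $Z=qW+(1-q)W'$ with $q\in(0,1)$. For every open cube $C'$ and $\delta>0$ there is $\omega\in\mathcal T(C')$ such that $Z+\omega$ takes values in $U$. Moreover, $Z+\omega$ equals $W$ and $W'$ on two finite unions of disjoint open cubes, of measure at least $(q-\delta)|C'|$ and $(1-q-\delta)|C'|$ respectively.
\end{lemma}

\begin{proof}
Write $W'-W=(t\,\xi\otimes\xi,S_0)$, with $|\xi|=1$ and $S_0\xi\cdot\xi=0$. Set $s=S_0\xi$ and $S_1=S_0+s\otimes\xi+\xi\otimes s$, so that $S_1\xi=2s$. For a scalar function $\psi$ define
\[
\mathcal D\psi:=(\xi\cdot\nabla\psi)\,S_1-\tfrac12\big(S_1\nabla\psi\otimes\xi+\xi\otimes S_1\nabla\psi\big).
\]
The double divergence of each of the two terms is $S_1:D^2(\xi\cdot\nabla\psi)$, so $\Div\Div\mathcal D\psi=0$. At points where $\nabla\psi=h\xi$ we have $\mathcal D\psi=hS_0$.

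Let $h:\R\to[q-1,q]$ be smooth and $1$-periodic, with mean zero. We choose it equal to $q-1$ and to $q$ on intervals of length almost $q$ and almost $1-q$ respectively. Let $h_1,h_2$ be periodic functions with $h_1'=h$ and $h_2'=h_1$. Let $\chi\in C_c^\infty(C';[0,1])$ equal $1$ on a slightly smaller cube. Set
\[
\omega:=\Big(D^2\big(tN^{-2}\chi\,h_2(Nx\cdot\xi)\big),\ \mathcal D\big(N^{-1}\chi\,h_1(Nx\cdot\xi)\big)\Big)\in\mathcal T(C').
\]
Then
\[
\omega=\chi\,h(Nx\cdot\xi)\,(W'-W)+O(1/N),
\]
and the error vanishes in the smaller cube. For large $N$, the field $Z+\omega$ therefore takes values in $U$, and it equals $W$ and $W'$ on open sets of almost the required measure. It remains to exhaust these sets by finitely many cubes.
\end{proof}

The second lemma uses the notation of the proof of Theorem \ref{main}.

\begin{lemma}\label{dense}
For every $w\in\mathcal X_0$ there are $w_j\in\mathcal X_0$ such that $w_j\rightharpoonup w$ and
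\[
\int_\Omega\dist(w_j,K'_\eps)\,dx\to0 .
\]
Moreover, for every ball $B\subset\Omega$ we have $w_j\in\mathcal G_B^+\cap\mathcal G_B^-$ for all large $j$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. For each $Z$ in the compact set $w(\overline\Omega)\subset U$, let $\omega_Z$ be given by Corollary \ref{osc}. Choose $r_Z\in(0,\delta)$ so small that two properties hold whenever $|Z'-Z|<r_Z$. First, $Z'+\omega_Z$ takes values in $U$. Second, the determinant of its first component is positive at one fixed point of $C$ and negative at another.

Finitely many of the balls $B(Z,r_Z)$ cover $w(\overline\Omega)$. Consider the cubes $x_l+N^{-1}C$ of the grid of side $1/N$ that are contained in $\Omega$. If $N$ is large, uniform continuity shows that $w$ maps each such cube into one of these balls, say $B(Z_l,r_{Z_l})$. On that cube, add to $w$ the field $\omega_{Z_l}(N(x-x_l))$.

The resulting field $w^N$ belongs to $\mathcal X_0$, and the determinant of its first component takes both signs in every cube. The added fields are uniformly bounded and have mean zero on each cube, so $w^N\rightharpoonup w$ as $N\to\infty$. The cubes exhaust $\Omega$ in measure, and therefore
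\[
\limsup_{N\to\infty}\int_\Omega\dist(w^N,K'_\eps)\,dx\le2\delta|\Omega| .
\]
Letting $\delta\to0$ and $N\to\infty$ along a diagonal sequence, we obtain the $w_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANP} N. Albin, V. Nesi, M. Palombaro, \emph{Differential inclusions and polycrystals}, arXiv:2402.06401.

\bibitem{BCW} A. Bhattacharya, J. Chen, M. Warren, \emph{Regularity of Hamiltonian stationary equations in symplectic manifolds}, Adv. Math. 424 (2023).

\bibitem{BOS} A. Bhattacharya, G. Orriols, A. Skorobogatova, preprint (2026). We quote the result from the introduction of \cite{BS2}.

\bibitem{BS1} A. Bhattacharya, A. Skorobogatova, \emph{Variational integrals on Hessian spaces: partial regularity for critical points}, Nonlinear Anal. (2025).

\bibitem{BS2} A. Bhattacharya, A. Skorobogatova, \emph{A singular minimizer of a uniformly convex Hessian-dependent functional}, arXiv:2611.20396.

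\bibitem{CW} J. Chen, M. Warren, \emph{On the regularity of Hamiltonian stationary Lagrangian submanifolds}, Adv. Math. 343 (2019), 316--352.

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009), 1417--1436.

\bibitem{HL} R. Harvey, H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{HMT} J. Hirsch, C. Mooney, R. Tione, \emph{On the Lawson--Osserman conjecture}, arXiv:2308.04997.

\bibitem{Ki} B. Kirchheim, \emph{Rigidity and geometry of microstructures}, Habilitation thesis, Leipzig, 2003.

\bibitem{LO} H. B. Lawson, R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977), 1--17.

\bibitem{MS} S. M\"uller, V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.

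\bibitem{NM} V. Nesi, G. W. Milton, \emph{Polycrystalline configurations that maximize electrical resistivity}, J. Mech. Phys. Solids 39 (1991), 525--542.

\bibitem{Oh} Y.-G. Oh, \emph{Volume minimization of Lagrangian submanifolds under Hamiltonian deformations}, Math. Z. 212 (1993), 175--192.

\bibitem{Sche} V. Scheffer, \emph{Regularity and irregularity of solutions to nonlinear second order elliptic systems of partial differential equations and inequalities}, Dissertation, Princeton University, 1974.

\bibitem{SW} R. Schoen, J. Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. 58 (2001), 1--86.

\bibitem{Sz} L. Sz\'ekelyhidi Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. 172 (2004), 133--152.

\bibitem{Ta} L. Tartar, \emph{Some remarks on separately convex functions}, in: Microstructure and Phase Transition, IMA Vol. Math. Appl. 54, Springer, 1993, 191--204.

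\end{thebibliography}

\end{document}
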